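\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage{thmtools}
\usepackage{cleveref}

\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[thm]{Question}

\title[Property (LR) and virtual specialness]{Property (LR), virtual specialness and a splitting theorem for RFRS groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A group has property (LR) if all of its finitely generated subgroups are virtual retracts. We show that a finitely presented group with (LR) virtually embeds in a right-angled Artin group as soon as it acts with finite stabilizers on some CAT(0) cube complex, or admits a hierarchy of splittings. No hyperbolicity, cocompactness or finite dimensionality is assumed. The proof combines an embedding theorem for graphs of groups with a splitting theorem for RFRS groups.

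We also show that a finitely generated RFRS group with (LR) and with no free abelian subgroup of infinite rank is finitely presented, virtually special and virtually free-by-abelian. If it contains no $\Z^2$ then it is hyperbolic.
\end{abstract}

\maketitle

\section{Introduction}

A subgroup $H$ of a group $G$ is a \emph{virtual retract} if the identity map of $H$ extends to a homomorphism $K\to H$, for some finite index subgroup $K\leqslant G$ containing $H$. Following Long and Reid \cite{LR}, we say that $G$ has \emph{property (LR)} if this holds whenever $H$ is finitely generated. The property was established for free groups by M.~Hall \cite{Hall}, for surface groups by Scott \cite{Scott} and for limit groups by Wilton \cite{Wilton}. Recently Minasyan \cite{Min-LR} proved it for virtually free groups and, more generally, for groups commensurable with $F\times\Z^n$, where $F$ is free.

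All finitely generated groups on this list are \emph{virtually special}. Throughout the paper this means that some finite index subgroup embeds in a finitely generated right-angled Artin group. Since the work of Haglund and Wise \cite{HW}, specialness has been the main source of virtual retractions. Our purpose is to go in the opposite direction and derive specialness from (LR).

Two definitions are needed for the statement. Let $\cH$ be the smallest class of groups that contains the trivial group and contains every group with a finite index subgroup acting on a tree with all vertex stabilizers in $\cH$. Groups in $\cH$ will be said to \emph{have a hierarchy}; no condition is imposed on the edge stabilizers. Following Agol \cite{Agol-RFRS}, a group $G$ is \emph{RFRS} if it has a chain $G=G_0\geqslant G_1\geqslant\cdots$ of finite index normal subgroups, with trivial intersection, such that $G_{i+1}$ contains the kernel of $G_i\to H_1(G_i;\Q)$ for each $i$. We write $\Z^\infty$ for the free abelian group of countably infinite rank.

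\begin{thm}\label{thm:main}
For a finitely presented group $G$ with property (LR) the following are equivalent:
\begin{itemize}
\item[(i)] $G$ is virtually special;
\item[(ii)] $G$ acts on a CAT(0) cube complex with finite vertex stabilizers;
\item[(iii)] $G$ has a hierarchy;
\item[(iv)] $G$ is virtually RFRS and does not contain $\Z^\infty$.
\end{itemize}
\end{thm}

The implications (ii)$\Rightarrow$(i) and (iii)$\Rightarrow$(i) are counterparts of Agol's theorem on cubulated hyperbolic groups \cite{Agol-VH} and of Wise's quasiconvex hierarchy theorem \cite{Wise}, with the algebraic condition (LR) in place of negative curvature. In (ii) the action need not be cocompact, and the complex need not be locally finite or finite dimensional. It is even enough that finitely generated subgroups of vertex stabilizers be virtually special, see \Cref{thm:cube}.

Neither of the standing hypotheses can be omitted. The simple groups of Burger and Mozes \cite{BM} satisfy (ii) and (iii). The integral Heisenberg group satisfies (iii) but not (i), so (LR) cannot be weakened to subgroup separability. The lamplighter group $(\Z/2\Z)\wr\Z$ has (LR) \cite{Min-VR} and acts properly on a product of two trees, but it is not virtually torsion-free. Under condition (iv), however, finite presentability becomes part of the conclusion.

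\begin{thm}\label{thm:RFRS}
Let $G$ be a finitely generated virtually RFRS group with (LR) that does not contain $\Z^\infty$. Then $G$ is finitely presented and virtually special. Moreover, a finite index subgroup of $G$ admits a homomorphism to some $\Z^d$ with free kernel.
\end{thm}

The structure in \Cref{thm:RFRS} comes from the following splitting theorem, which does not involve (LR). A more detailed version is given in \Cref{thm:split-full}.

\begin{thm}\label{thm:split}
Every non-trivial finitely generated RFRS group has a finite index subgroup that splits as a finite graph of finitely generated groups, where the underlying graph is not a tree and every edge group is a free factor of both adjacent vertex groups.
\end{thm}

This rests on the work of Kielak \cite{Kielak}, whose fibering theorem gives such a splitting, with edge groups equal to vertex groups, when the first $L^2$-Betti number vanishes. In cohomological dimension two, Fisher \cite{Fisher} and Fisher, Linton and S\'anchez-Peralta \cite{FLS} characterized the RFRS groups that are virtually free-by-cyclic, the latter authors in terms of coherence. \Cref{thm:split} makes no assumption on dimension, $L^2$-Betti numbers or finite presentability.

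Here is how these results fit together. Minasyan's proof in \cite{Min-LR} starts by embedding a graph of finite groups in a multiple special HNN-extension of a finite group. In \Cref{sec:embed} we extend this construction to infinite vertex groups. It shows that a graph of virtually special groups is virtually special if the vertex groups are virtual retracts and the edge groups are free factors. An arbitrary splitting of a group with (LR) has no reason to be of this form, but it can still be used to show that the group is virtually RFRS. We then discard the given splitting and replace it with the one from \Cref{thm:split}. In the new splitting, (LR) forces every non-cyclic Grushko factor $P$ of a vertex group to lie in a subgroup $P\times\Z$. Hence a counterexample to \Cref{thm:RFRS} would contain the product of another counterexample with $\Z$, and repeating this produces $\Z^\infty$.

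In the absence of $\Z^2$ there are no such factors $P$, and hyperbolicity follows.

\begin{cor}\label{cor:hyp}
Let $G$ be a group with (LR) that does not contain $\Z^2$. Suppose that either $G$ is finitely generated and virtually RFRS, or $G$ is finitely presented and satisfies (ii) or (iii) of \Cref{thm:main}. Then $G$ is hyperbolic, locally quasiconvex, virtually compact special and virtually free-by-cyclic.
\end{cor}

The conditions of \Cref{thm:main} are inherited by subgroups and hold in many groups that are far from being special. One-relator groups have hierarchies by the Magnus--Moldavanskii method \cite[Section~IV.5]{LS}, and poly-free groups have them by induction on the length of a defining series. Lattices in products of locally finite trees and Thompson's group $V$ \cite{Farley} satisfy (ii). Thus every finitely presented subgroup with (LR) of any of these groups is virtually special and, in particular, linear over $\Z$. Since pure braid groups are RFRS \cite{WY}, \Cref{thm:RFRS} gives the same conclusion for finitely generated subgroups with (LR) of braid groups.

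We have not been able to decide whether the equivalent conditions of \Cref{thm:main} always hold.

\begin{question}\label{q:all}
Is every finitely presented group with (LR) virtually special?
\end{question}

By \Cref{cor:minimal}, a counterexample that is not a torsion group would contain another counterexample as a subgroup of infinite index. We also point out that we obtain \emph{compact} specialness only in the setting of \Cref{cor:hyp}, and that we do not address the conjectures on finite index supergroups made in \cite{Min-LR}.

\section{Embedding graphs of groups}\label{sec:embed}

All actions on trees are without edge inversions, which can always be arranged by subdividing. If $K$ acts on a tree then $K_v$ and $K_e$ denote the stabilizers of a vertex $v$ and an edge $e$. The reverse of an oriented edge $e$ is $e^{-1}$. A \emph{standard subgroup} of a right-angled Artin group is one generated by a subset of the standard generators.

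\subsection{Embedding in multiple special HNN-extensions}
The next lemma is modelled on \cite[Lemmas~2.3 and~2.4]{Min-LR}, where the group $R$ is finite.

\begin{lemma}\label{lem:HNN}
Let a group $K$ act on a tree $T$, and let $e_1,\dots,e_m$ represent the $K$-orbits of unoriented edges. Suppose that a homomorphism $f:K\to R$ is injective on every vertex stabilizer, and that $L_1,\dots,L_m\leqslant R$ satisfy
\begin{equation}\label{eq:closed}
K_v\cap f^{-1}(L_i)=K_{e_i},\quad\text{for both endpoints $v$ of $e_i$ and all $i$.}
\end{equation}
Then $K$ embeds in
\[R^+=\langle R,t_1,\dots,t_m\mid t_ixt_i^{-1}=x,\text{ for all }x\in L_i,\ i=1,\dots,m\rangle.\]
\end{lemma}

\begin{proof}
Orient each $e_i$. Every oriented edge of $T$ has the form $ke_i^{\varepsilon}$, where $i$ and $\varepsilon=\pm1$ are unique and $k\in K$ is unique up to right multiplication by $K_{e_i}$. As $f(K_{e_i})\subseteq L_i$, the formula
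\[\tau(ke_i^\varepsilon)=f(k)t_i^\varepsilon f(k)^{-1}\in R^+\]
is well-defined. We have $\tau(e^{-1})=\tau(e)^{-1}$ and $\tau(ke)=f(k)\tau(e)f(k)^{-1}$. For vertices $u,v$, let $\tau(u,v)$ be the product of the values of $\tau$ along a path from $u$ to $v$; it does not depend on the path because $T$ is a tree. Fix a vertex $o$ and set $\psi(k)=\tau(o,ko)f(k)$. Then
\[\psi(kl)=\tau(o,ko)\,\tau(ko,klo)\,f(k)f(l)=\tau(o,ko)f(k)\,\tau(o,lo)f(l)=\psi(k)\psi(l),\]
so $\psi:K\to R^+$ is a homomorphism.

Let $1\ne k\in K$. If $ko=o$ then $\psi(k)=f(k)\neq1$. Otherwise, let $k_1e_{i_1}^{\varepsilon_1},\dots,k_ne_{i_n}^{\varepsilon_n}$ be the edges of the geodesic from $o$ to $ko$, so that
\[\psi(k)=f(k_1)\,t_{i_1}^{\varepsilon_1}\,f(k_1^{-1}k_2)\,t_{i_2}^{\varepsilon_2}\cdots t_{i_n}^{\varepsilon_n}\,f(k_n^{-1}k).\]
Suppose that $i_j=i_{j+1}=i$ and $\varepsilon_{j+1}=-\varepsilon_j$. Then $k_j^{-1}k_{j+1}$ fixes the terminal vertex of $e_i^{\varepsilon_j}$, and it does not fix $e_i$ because a geodesic does not backtrack. By \eqref{eq:closed}, $f(k_j^{-1}k_{j+1})\notin L_i$. Hence $\psi(k)\ne1$ by Britton's Lemma \cite[Section~IV.2]{LS}.
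\end{proof}

\begin{lemma}\label{lem:freeprod}
Let $A=C*B$, where $C$ and $B$ are virtually special. Then there are a finite index subgroup $A_0\leqslant A$, a right-angled Artin group $R$ with a standard subgroup $\Lambda$, and an embedding $\alpha:A_0\to R$ such that $\alpha^{-1}(\Lambda)=A_0\cap C$. In particular, $A$ is virtually special.
\end{lemma}

\begin{proof}
Choose finite index normal subgroups $C_0\lhd C$ and $B_0\lhd B$ that embed in right-angled Artin groups, and let $A_0$ be the kernel of $A\to C/C_0\times B/B_0$. Then $A_0\cap C=C_0$. By the Kurosh Subgroup Theorem, $A_0=C_0*B_1$, where $B_1$ is a free product of finitely many copies of $C_0$, $B_0$ and $\Z$. Embed $C_0$ and $B_1$ in right-angled Artin groups $\Lambda$ and $\Lambda'$, and let $\alpha:A_0\to R=\Lambda*\Lambda'$ be the free product of these embeddings.
\end{proof}

\begin{prop}\label{prop:special}
Let $G$ act on a tree $T$ with finitely many orbits of edges. Suppose that every vertex stabilizer is virtually special and is a virtual retract of $G$, and that $G_e$ is a free factor of $G_v$ whenever $v$ is an endpoint of $e$. Then $G$ is virtually special.
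\end{prop}

\begin{proof}
We may assume that $T$ has an edge. Let $e$ be an oriented edge with initial vertex $v$. Apply \Cref{lem:freeprod} with $A=G_v$ and $C=G_e$, and precompose the resulting embedding with a virtual retraction onto $G_v$. This gives a homomorphism $f_e$ from a finite index subgroup of $G$ to a right-angled Artin group $R_e$ with a distinguished standard subgroup $\Lambda_e$.

Do this for one edge in each $G$-orbit of oriented edges, and choose a finite index normal subgroup $K\lhd G$ on which all these homomorphisms are defined. For any other edge $ge$, $g\in G$, use the homomorphism $k\mapsto f_e(g^{-1}kg)$. Thus for \emph{every} oriented edge $e$, with initial vertex $v$, we have a homomorphism $f_e:K\to R_e$ such that
\[f_e\text{ is injective on }K_v\quad\text{and}\quad K_v\cap f_e^{-1}(\Lambda_e)=K_e.\]

Let $e_1,\dots,e_m$ represent the $K$-orbits of unoriented edges, and orient them. Let
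\[f:K\to R=\prod_{i=1}^m\bigl(R_{e_i}\times R_{e_i^{-1}}\bigr)\]
be the product of the corresponding homomorphisms. Define $L_i\leqslant R$ by replacing the $i$-th factor with $\Lambda_{e_i}\times\Lambda_{e_i^{-1}}$ and keeping all other factors. The hypotheses of \Cref{lem:HNN} are satisfied, so $K$ embeds in $R^+$. Each $L_i$ is a standard subgroup of the right-angled Artin group $R$, hence $R^+$ is again a right-angled Artin group.
\end{proof}

Retractions onto vertex groups have also been used to prove virtual specialness by Merladet Urig\"uen and Minasyan \cite{MM}, for tubular groups, and by Li \cite{Li}, for doubles and other graphs of groups with constant vertex groups.

\subsection{A combination theorem for RFRS groups}
If the edge groups are only known to be virtual retracts, we can still prove a weaker conclusion. Subgroups of RFRS groups are RFRS, and RFRS groups are torsion-free. Free groups are RFRS, and right-angled Artin groups are virtually RFRS \cite{Agol-RFRS}.

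For a finitely generated group $K$, put $K^{(1)}=K$, and let $K^{(n+1)}$ be the intersection of the kernels of all homomorphisms $K^{(n)}\to\Z/n!\,\Z$ that factor through $\Z$. These are characteristic subgroups of finite index in $K$. If their intersection is trivial then $K$ is RFRS.

\begin{lemma}\label{lem:tower}
Let $Q$ be RFRS, with a chain $(Q_i)$ as in the definition, and let $\alpha:K^{(m)}\to Q$ be a homomorphism. Then for each $i$ we have $\alpha(K^{(n)})\subseteq Q_i$ for all sufficiently large $n$. In particular, $\alpha$ kills $\bigcap_nK^{(n)}$.
\end{lemma}

\begin{proof}
Use induction on $i$, the case $i=0$ being trivial. Choose $n\geq|Q_i:Q_{i+1}|$ with $\alpha(K^{(n)})\subseteq Q_i$. The induced map $K^{(n)}\to Q_i/Q_{i+1}$ factors through the image $A$ of $K^{(n)}$ in $H_1(Q_i;\Q)$, which is free abelian of finite rank. The subgroup $K^{(n+1)}$ maps into $n!\,A$, so $\alpha(K^{(n+1)})\subseteq Q_{i+1}$.
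\end{proof}

\begin{prop}\label{prop:RFRS}
Let a finitely generated group $G$ act on a tree $T$ with finitely many orbits of edges. If all vertex and edge stabilizers are virtual retracts of $G$ and all vertex stabilizers are virtually RFRS, then $G$ is virtually RFRS.
\end{prop}

\begin{proof}
Again assume that $T$ has an edge. For an oriented edge $e$ with initial vertex $v$, choose a RFRS subgroup $Q_e$ of finite index in $G_v$. On a suitable finite index subgroup of $G$, virtual retractions onto $G_v$ and onto $G_e$ are both defined and take values in $Q_e$. An element of $G_v$ in this subgroup has the same image under both maps precisely when it lies in $G_e$. Using orbit representatives and conjugation as in the proof of \Cref{prop:special}, we find a finite index normal subgroup $K\lhd G$ and, for every oriented edge $e$ with initial vertex $v$, homomorphisms $\alpha_e,\beta_e$ from $K$ to a common RFRS group, such that
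\[\alpha_e\text{ is injective on }K_v\quad\text{and}\quad K_e=\{k\in K_v\mid\alpha_e(k)=\beta_e(k)\}.\]

We claim that distinct edges $e,e'$ with the same initial vertex $v$ lie in different $K^{(n)}$-orbits for all large $n$. The set of $k\in K$ with $ke=e'$ is either empty or a left coset of $K_e$ contained in $K_v\setminus K_e$. On such a coset the function $k\mapsto\alpha_e(k)\beta_e(k)^{-1}$ takes a constant value $c\neq1$. Choose a term of the RFRS chain not containing $c$. By \Cref{lem:tower}, both $\alpha_e$ and $\beta_e$ map $K^{(n)}$ into this term for large $n$, and then $K^{(n)}$ misses the coset. This proves the claim.

Now let $g\in\bigcap_nK^{(n)}$ and let $o$ be a vertex of $T$. Suppose that $go\ne o$. By the claim, for some $n$ the geodesic from $o$ to $go$ projects to a non-trivial closed path without backtracking in the graph $K^{(n)}\backslash T$. So $g$ has non-trivial image under the natural homomorphism from $K^{(n)}$ to the free group $\pi_1(K^{(n)}\backslash T)$, which contradicts \Cref{lem:tower}. Hence $g\in K_o$. For an edge $e$ starting at $o$, \Cref{lem:tower} gives $\alpha_e(g)=1$, so $g=1$. Therefore $K$ is RFRS.
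\end{proof}

\section{Splitting RFRS groups}\label{sec:split}

Throughout this section $G$ is a non-trivial RFRS group with a finite generating set $S\not\ni1$. Its Cayley graph $\Gamma$ has one edge from $g$ to $gs$ for each $(g,s)\in G\times S$.

\subsection{Colouring the Cayley graph}
For an epimorphism $\varphi:K\to\Z$, the \emph{Novikov ring} $\cN_\varphi$ consists of the formal sums $\sum_{k\in K}q_kk$, $q_k\in\Q$, whose support contains, for each $n\in\Z$, only finitely many $k$ with $\varphi(k)\geq n$. We use the following facts about the Linnell division ring. All modules are left modules.

\begin{thm}[{\cite{Kielak}}]\label{thm:Kielak}
The ring $\Q G$ embeds in a division ring $\cD(G)$ with the properties below, where $\cD(K)$ denotes the division subring generated by $\Q K$, for $K\leqslant G$.
\begin{itemize}
\item[(a)] If $K\lhd G$ has finite index then the multiplication map $\cD(K)\otimes_{\Q K}\Q G\to\cD(G)$ is bijective.
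\item[(b)] If $K\leqslant G$ has finite index and $\varphi:K\to\Z$ is an epimorphism, then $\cD(K)$ and $\cN_\varphi$ embed in a common division ring, by embeddings that agree on $\Q K$.
\item[(c)] Suppose that a homomorphism of finitely generated free $\Q G$-modules becomes an isomorphism after applying $\cD(G)\otimes_{\Q G}-$. Then there are a finite index subgroup $K\lhd G$ and an epimorphism $\varphi:K\to\Z$ such that it also becomes an isomorphism after applying either $\cN_{\varphi}\otimes_{\Q K}-$ or $\cN_{-\varphi}\otimes_{\Q K}-$.
\end{itemize}
\end{thm}

Parts (a) and (b) hold for all torsion-free groups satisfying the Atiyah conjecture, see also \cite[Chapter~10]{Luck}; in (b) one can take a ring of twisted Laurent series over $\cD(\ker\varphi)$. Part (c) is \cite[Theorem~5.2]{Kielak} applied to a chain complex with two terms, see also \cite[Theorem~7.1]{OS}. Its conclusion persists on passing to a finite index subgroup of $K$ and rescaling $\varphi$, so there is no loss in asking $K$ to be normal.

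\begin{lemma}\label{lem:colour}
There exist a finite index subgroup $K\lhd G$, an epimorphism $\varphi:K\to\Z$, an integer $L\geq1$, a $G$-invariant colouring of the edges of $\Gamma$ in red and blue, and an integer-valued \emph{height function} $h$ on the vertices and edges of $\Gamma$, such that $h(1)=0$, $h(kx)=h(x)+\varphi(k)$ for all $k\in K$, and the following hold.
\begin{itemize}
\item[(a)] If $x$ is an endpoint of an edge $e$ then $|h(x)-h(e)|\leq L$.
\item[(b)] If the support of a finite rational $1$-cycle in $\Gamma$ contains a blue edge $e$, then it contains a red edge of height at least $h(e)-L$.
\item[(c)] The endpoints of each red edge $r$ are joined by a path all of whose edges have heights in $[h(r)-L,h(r)+L]$, and all of whose red edges have heights strictly less than $h(r)$.
\item[(d)] Statements (b) and (c) also hold with $-h$ in place of $h$.
\end{itemize}
\end{lemma}

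\begin{proof}
Let $C=(\Q G)^S$ be the module of rational $1$-chains of $\Gamma$, let $Z\leqslant C$ be the submodule of cycles, and let $W$ be the $\cD(G)$-span of $Z$ in $\cD(G)^S$. By linear algebra, there is $S_1\subseteq S$ such that the coordinate projection $W\to\cD(G)^{S_1}$ is an isomorphism. Colour the edges with labels in $S_1$ red and all other edges blue. Let $\pi:C\to C'=(\Q G)^{S_1}$ be the projection that forgets the blue edges.

Choose a basis of $W$ consisting of elements of $Z$, and let $Z'\leqslant Z$ be the free $\Q G$-module it generates. Then $\pi:Z'\to C'$ becomes an isomorphism over $\cD(G)$. Let $K$ and $\varphi$ be provided by \Cref{thm:Kielak}.(c). Define $h$ to be $0$ on a set of representatives of the finitely many $K$-orbits of vertices and edges, including the vertex $1$, and extend it by the rule in the statement. Then (a) holds for all large $L$.

Write $\cN=\cN_\varphi$; all tensor products below are over $\Q K$. The module $\cN\otimes C$ consists of the possibly infinite $1$-chains that have only finitely many edges above any given height. Since $\pi:\cN\otimes Z'\to\cN\otimes C'$ is an isomorphism, there is an $\cN$-linear map
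\[\sigma:\cN\otimes C'\to\cN\otimes C,\]
with image in the $\cN$-span of $Z'$, such that $\pi\sigma$ is the identity. We claim that
\begin{equation}\label{eq:recover}
z=\sigma(\pi(z)),\quad\text{for every }z\in Z.
\end{equation}
Let $\cE$ be a division ring as in \Cref{thm:Kielak}.(b). The $\Q K$-module $C$ is free, so $\cN\otimes C$ and $\cD(K)\otimes C$ both embed in $\cE\otimes C$. By \Cref{thm:Kielak}.(a), $z$ belongs to the $\cD(K)$-span of $Z'$. Hence both sides of \eqref{eq:recover} lie in the $\cE$-span of $Z'$. They have the same image under $\pi$, and $\pi$ is injective on this span because $\pi:\cE\otimes Z'\to\cE\otimes C'$ is an isomorphism. This proves \eqref{eq:recover}.

There are finitely many $K$-orbits of red edges. So, if $L$ is large, then for every red edge $r$ the chain $\sigma(r)$ is supported at heights at most $h(r)+L$. By \eqref{eq:recover}, a cycle $z$ is a linear combination of the chains $\sigma(r)$, where $r$ runs over the red edges in its support. This gives (b).

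To prove (c), write $\sigma(r)=\sum_{j=1}^n\lambda_jy_j$, with $\lambda_j\in\cN$ and $y_j\in Z'$. Discarding from each $\lambda_j$ the terms with sufficiently negative values of $\varphi$, we obtain a finite cycle $z$ such that $\sigma(r)-z$ is supported at heights less than $h(r)$. As $\pi(\sigma(r))=r$, the edge $r$ has coefficient $1$ in $z$, and all other red edges of $z$ are lower than $r$. An edge in the support of a finite $1$-cycle cannot be a separating edge of that support. Hence the endpoints of $r$ are joined by a path using only other edges of $z$. Choose such paths for orbit representatives, translate them by $K$ and enlarge $L$; then (c) holds.

The same arguments with $\cN_{-\varphi}$ in place of $\cN_\varphi$ give (d), after enlarging $L$ once more.
\end{proof}

Condition (c) is a relative form of the criterion underlying Sikorav's theorem, as used in \cite{Kielak}. Condition (b) will make blue edges separating at the moment they appear in a filtration by height. A similar role is played by order-essential edges in Mineyev's proof of the Hanna Neumann conjecture \cite{Mineyev}.

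\subsection{Constructing the tree}
Fix the data from \Cref{lem:colour} and put $N=\ker\varphi$. For $n\in\Z$, let $\Gamma_n$ consist of
\begin{itemize}
\item the red edges $e$ with $|h(e)-n|\leq L$,
\item the blue edges $e$ with $|h(e)-n|\leq 3L$,
\item the vertices $x$ with $|h(x)-n|\leq 4L$.
\end{itemize}
This is a subgraph of $\Gamma$ by \Cref{lem:colour}.(a), and $k\Gamma_n=\Gamma_{n+\varphi(k)}$ for $k\in K$. For $a\leq b$ set $\Gamma_{a,b}=\bigcup_{n=a}^b\Gamma_n$. The group $N$ acts on $\Gamma_{a,b}$ freely and with finite quotient. Consequently, $\Gamma_{a,b}$ has finitely many $N$-orbits of connected components, and the stabilizer $N_X$ of a component $X$ acts on $X$ with finite quotient. In particular, $N_X$ is finitely generated.

\begin{lemma}\label{lem:slab}
Let $a\leq b$, and let $X$ be a component of $\Gamma_{a,b+1}$. Call a vertex or an edge \emph{new} if it is in $\Gamma_{a,b+1}$ but not in $\Gamma_{a,b}$.
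\begin{itemize}
\item[(i)] No finite $1$-cycle in $\bigcup_{n\leq b+1}\Gamma_n$ has a new blue edge in its support.
\item[(ii)] Let $Y$ be obtained from $X$ by deleting the new red edges and collapsing each component of $\Gamma_{a,b}$ contained in $X$ to a vertex. Then $Y$ is a tree.
\item[(iii)] We have $N_X=N_{U_1}*\dots*N_{U_s}*F$, where $F$ is free of finite rank and $U_1,\dots,U_s$ represent the $N_X$-orbits of components of $\Gamma_{a,b}$ contained in $X$. Any one such component may be chosen as $U_1$.
\end{itemize}
Statement (iii) also holds for the components $X$ of $\Gamma_{a-1,b}$.
\end{lemma}

\begin{proof}
A new blue edge has height $b+1+3L$. By \Cref{lem:colour}.(b), a cycle containing it also contains a red edge of height at least $b+1+2L$. The red edges of $\bigcup_{n\leq b+1}\Gamma_n$ have heights at most $b+1+L$, so (i) follows.

A new red edge has height $b+1+L$. By \Cref{lem:colour}.(c), its endpoints are joined by a path whose red edges have heights in $[b+1,b+L]$ and whose blue edges have heights in $[b+1,b+1+2L]$. This path lies in $\Gamma_b$. Therefore deleting the new red edges does not disconnect $X$, and $Y$ is connected. The edges of $Y$ are the new blue edges of $X$. An embedded circuit in $Y$ could be completed, by paths in $\Gamma_{a,b}$, to a cycle contradicting (i). This proves (ii).

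The group $N_X$ acts on the tree $Y$ with finite quotient and trivial edge stabilizers. Each vertex of $Y$ is either a component of $\Gamma_{a,b}$ or a new vertex of $\Gamma$, and in the latter case its stabilizer is trivial. Now (iii) follows from Bass--Serre theory. The last statement is proved in the same way, using \Cref{lem:colour}.(d).
\end{proof}

\begin{thm}\label{thm:split-full}
Let $G$ be a non-trivial finitely generated RFRS group. There are a finite index subgroup $K\leqslant G$, an epimorphism $\varphi:K\to\Z$ and an action of $K$ on a tree $T$ with the following properties.
\begin{itemize}
\item[(i)] There are finitely many orbits of edges, and all vertex and edge stabilizers are finitely generated.
\item[(ii)] Each vertex $v$ has a level $\ell(v)\in\Z$, such that $\ell(kv)=\ell(v)+\varphi(k)$ for $k\in K$, and the levels of adjacent vertices differ by $1$.
\item[(iii)] For each vertex $v$ we have $K_v=K_{e_1}*\dots*K_{e_s}*F$, where $F$ is free and $e_1,\dots,e_s$ represent the $K_v$-orbits of edges going down from $v$. There is also such a decomposition for the edges going up from $v$.
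\item[(iv)] The group $\ker\varphi$ is the free product of a free group and a family of edge stabilizers.
\end{itemize}
\end{thm}

\begin{proof}
Let the vertices of $T$ be the pairs $(n,X)$, where $n\in\Z$ and $X$ is a component of $\Gamma_{n,n+1}$, and put $\ell(n,X)=n$. Let the edges be the pairs $(n,U)$, where $U$ is a component of $\Gamma_n$. Such an edge joins $(n-1,X')$ to $(n,X)$, where $X'$ and $X$ are the components containing $U$. The group $K$ acts by $k(n,X)=(n+\varphi(k),kX)$, and similarly on edges. The stabilizers of $(n,X)$ and $(n,U)$ are $N_X$ and $N_U$. So (i) and (ii) hold, and (iii) is \Cref{lem:slab}.(iii) applied to the inclusions of $\Gamma_n$ and of $\Gamma_{n+1}$ in $\Gamma_{n,n+1}$.

Let us check that $T$ is connected. For a vertex $x$ of $\Gamma$, the edges $(n,U)$ with $x\in U$ form a path in $T$, because $\{n\mid x\in\Gamma_n\}$ is an interval. These paths cover $T$. If $x$ and $y$ are joined by an edge $e$ of $\Gamma$ then they lie in the same component of $\Gamma_{h(e)}$, so their paths meet. Since $\Gamma$ is connected, so is $T$.

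Suppose that $T$ contains an embedded circuit, and let $(n,X)$ be a vertex of maximal level on it. The two edges of the circuit at this vertex are $(n,U)$ and $(n,U')$, for distinct components $U,U'\subseteq X$ of $\Gamma_n$. Use the terminology of \Cref{lem:slab} with $a=b=n$. Let $X^*\subseteq\bigcup_{m\leq n+1}\Gamma_m$ be the union of the components corresponding to all the other vertices of the circuit. Then $X^*$ is connected and contains $U$ and $U'$. It contains no new blue edge of $X$: components of level less than $n$ have no new edges, and the other components of level $n$ are disjoint from $X$. Choose a path in $X$ from $U$ to $U'$ that avoids new red edges and projects to the geodesic between these two vertices of the tree $Y$. Close it up by a path in $X^*$. The resulting cycle has coefficient $\pm1$ on some new blue edge, contradicting \Cref{lem:slab}.(i). Thus $T$ is a tree.

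It remains to prove (iv). Call a subgroup of $N$ \emph{admissible} if it has the form described in (iv). By \Cref{lem:slab}.(iii) and induction on $b-a$, the stabilizer of every component of every $\Gamma_{a,b}$ is admissible. Let $X_0\subseteq X_1\subseteq\cdots$ be the components containing the vertex $1$ in the graphs
\[\Gamma_{0,0}\subseteq\Gamma_{0,1}\subseteq\Gamma_{-1,1}\subseteq\Gamma_{-1,2}\subseteq\cdots.\]
Each $g\in N$ is a vertex of some $X_j$, and then $gX_j=X_j$. Hence $N=\bigcup_jN_{X_j}$. By \Cref{lem:slab}.(iii), $N_{X_{j+1}}=N_{X_j}*B_j$, with $B_j$ admissible. Therefore $N=N_{X_0}*B_0*B_1*\cdots$ is admissible.
\end{proof}

By (iii), every edge stabilizer is a free factor of the stabilizers of both endpoints. The graph $K\backslash T$ is not a tree because $\varphi$ kills all vertex stabilizers. So \Cref{thm:split} is proved.

By an \emph{essential factor} of a group we mean a free factor that is neither cyclic nor a non-trivial free product. By the theorems of Grushko and Kurosh, a finitely generated torsion-free group has finitely many conjugacy classes of essential factors, and is the free product of suitable representatives of these classes and a free group of finite rank.

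\begin{lemma}\label{lem:periodic}
In the notation of \Cref{thm:split-full}, every essential factor $P$ of a vertex stabilizer $K_v$ is normalized by an element $k\in K$ with $\varphi(k)\neq0$.
\end{lemma}

\begin{proof}
By (iii) and the Kurosh Subgroup Theorem, $P\leqslant K_e$ for some edge $e$ going up from $v$ to a vertex $v_1$. Being a free factor of $K_v$, the group $P$ is a free factor of the subgroup $K_e$, and hence of $K_{v_1}$. Repeating this, we find vertices $v_1,v_2,\dots$, with $\ell(v_j)=\ell(v)+j$, such that $P$ is an essential factor of every $K_{v_j}$. There are only finitely many $K$-orbits of pairs consisting of a vertex and an essential factor of its stabilizer. So there exist $i<j$ and $k\in K$ with $kv_i=v_j$ and $kPk^{-1}=P$. By (ii), $\varphi(k)=j-i\ne0$.
\end{proof}

\section{Virtual specialness of groups with (LR)}

Property (LR) passes to subgroups and implies that finitely generated subgroups are separable \cite[Lemmas~3.2 and~5.1]{Min-VR}. Finite presentability passes to finite index subgroups and to retracts. Thus, if $G$ is finitely presented and has (LR), then the same is true of every finitely generated subgroup of $G$.

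\subsection{RFRS groups}

\begin{lemma}\label{lem:product}
In the notation of \Cref{thm:split-full}, suppose that $K$ has (LR). If $P$ is an essential factor of a vertex stabilizer, then $K$ contains a direct product $P\times\langle z\rangle$, where $z$ has infinite order.
\end{lemma}

\begin{proof}
Let $\rho$ be a virtual retraction onto $P$, and let $k$ be given by \Cref{lem:periodic}. After replacing $k$ by a power, we may assume that it lies in the domain of $\rho$. Then $z=k\rho(k)^{-1}$ belongs to $\ker\rho$ and normalizes $P$, so $[z,P]\subseteq P\cap\ker\rho=\{1\}$. Since $\varphi(P)=\{0\}$ and $\varphi(z)=\varphi(k)\ne0$, the element $z$ has infinite order and $\langle z\rangle\cap P=\{1\}$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:RFRS}]
Call a group \emph{tame} if it is finitely presented, is virtually special, and has a finite index subgroup that maps to some $\Z^d$ with free kernel. Tameness passes to finite index supergroups, so we may assume that $G$ is RFRS.

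We will show that if a finitely generated subgroup $H\leqslant G$ is not tame, then $H$ contains $P\times\Z$, where $P$ is again finitely generated and not tame. This suffices. Indeed, if $P_0=G$ were not tame, we would obtain subgroups $P_{i+1}\times\langle z_{i+1}\rangle\leqslant P_i$ for all $i\geq0$, and then $\langle z_1,z_2,\dots\rangle\cong\Z^\infty$.

Apply \Cref{thm:split-full} to $H$, obtaining $K$, $\varphi$ and $T$. In view of \Cref{lem:product}, it is enough to assume that all essential factors of vertex stabilizers are tame and to deduce that $K$ is tame. Under this assumption each $K_v$ is finitely presented, and it is virtually special by \Cref{lem:freeprod}. The edge stabilizers are finitely generated, so $K$ is finitely presented. The vertex stabilizers are virtual retracts by (LR), so $K$ is virtually special by \Cref{prop:special}.

Let $A_1,\dots,A_s$ represent the $K$-conjugacy classes of essential factors of vertex stabilizers. For each $i$, compose a virtual retraction onto $A_i$ with a homomorphism from a finite index subgroup of $A_i$ to some $\Z^{d_i}$ with free kernel. Call the composition $\theta_i$, and choose a finite index normal subgroup $K'\lhd K$ on which all $\theta_i$ are defined. Since the targets are abelian, there are only finitely many distinct maps on $K'$ of the form $x\mapsto\theta_i(k^{-1}xk)$, $k\in K$. Let $\theta:K'\to\Z^d$ be the product of all these maps and of $\varphi|_{K'}$.

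Then $\ker\theta\leqslant\ker\varphi$, and $\ker\theta$ meets every conjugate of every $A_i$ in a free group. An essential factor of an edge stabilizer is also an essential factor of a vertex stabilizer. So, by \Cref{thm:split-full}.(iv), $\ker\varphi$ is a free product of a free group and conjugates of the $A_i$. The Kurosh Subgroup Theorem now shows that $\ker\theta$ is free. Hence $K$ is tame.
\end{proof}

\subsection{Groups acting on trees and cube complexes}
We say that a group is \emph{locally virtually special} if all of its finitely generated subgroups are virtually special.

\begin{prop}\label{prop:tree}
Let $G$ be a finitely presented group with (LR). If $G$ acts on a tree $T$ with locally virtually special vertex stabilizers, then $G$ is virtually special.
\end{prop}

\begin{proof}
Since $G$ is finitely presented, Dunwoody's resolution theorem \cite[Theorem~VI.4.4]{DD} provides an action of $G$ on a tree $T'$, with finitely many orbits of edges and finitely generated vertex and edge stabilizers, such that each vertex stabilizer of $T'$ fixes a vertex of $T$. The vertex stabilizers of $T'$ are then virtually special, and hence virtually RFRS. All vertex and edge stabilizers of $T'$ are virtual retracts by (LR). Therefore $G$ is virtually RFRS by \Cref{prop:RFRS}.

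The ranks of the free abelian subgroups of a virtually special group are bounded, and $T'$ has finitely many orbits of vertices. Whenever $\Z^n$ acts on a tree, some subgroup isomorphic to $\Z^{n-1}$ fixes a vertex. It follows that $G$ does not contain $\Z^\infty$, and \Cref{thm:RFRS} applies.
\end{proof}

To pass from cube complexes to trees we use Dunwoody's tracks \cite{Dunwoody}, together with Scott's method \cite{Scott} of removing self-intersections in a finite cover.

\begin{lemma}\label{lem:tracks}
Let $G$ be a finitely presented subgroup separable group acting on a CAT(0) cube complex $X$. Then some finite index subgroup $K\leqslant G$ acts on trees $T_1,\dots,T_m$ in such a way that every subgroup of $K$ fixing a vertex in each $T_j$ has bounded orbits in $X$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the universal cover of a finite simplicial $2$-complex with fundamental group $G$, and let $p$ be a $G$-equivariant map from the vertices of $\Sigma$ to the vertices of $X$. Say that a hyperplane $\mathfrak h$ of $X$ \emph{cuts} an edge $xy$ of $\Sigma$ if it separates $p(x)$ from $p(y)$. In each triangle, $\mathfrak h$ cuts either no edges or exactly two. Take the midpoints of all edges cut by $\mathfrak h$, and join two of them by a segment whenever they lie in a common triangle. The components of the resulting graph are the \emph{tracks of $\mathfrak h$}. Tracks of different hyperplanes are regarded as different even if they coincide as sets. Since $\Sigma$ is simply connected, every track separates it into two components \cite{Dunwoody}.

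An edge $xy$ meets exactly $d(p(x),p(y))$ tracks, where $d$ is the edge-path metric on $X$. Hence there are finitely many $G$-orbits of pairs consisting of an edge of $\Sigma$ and a track meeting it. It follows that there are finitely many orbits of tracks, and that the stabilizer $G_\tau$ of a track $\tau$ acts on $\tau$ freely and cocompactly. So $G_\tau$ is finitely generated, and $\tau$ meets only finitely many $G_\tau$-orbits of tracks. Therefore the set
\[\{g\in G\setminus G_\tau\mid g\tau\cap\tau\neq\emptyset\}\]
is a finite union of double cosets $G_\tau gG_\tau$. By separability, it is disjoint from some finite index subgroup of $G$ containing $G_\tau$. Choose such a subgroup for one track in each $G$-orbit, and let $K\lhd G$ be a finite index subgroup contained in all of them.

Distinct tracks in the same $K$-orbit are now disjoint. Thus each of the finitely many $K$-orbits of tracks has a dual tree $T_j$, whose vertices are the complementary regions in $\Sigma$ and whose edges are the tracks. Fix a vertex $x$ of $\Sigma$, and let $x_j\in T_j$ be the region containing it. If a hyperplane separates $p(x)$ from $kp(x)$, where $k\in K$, then it cuts an odd number of edges of any edge path from $x$ to $kx$. One of its tracks then crosses this path an odd number of times, and so separates $x$ from $kx$. Consequently,
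\[d(p(x),kp(x))\leq\sum_{j=1}^m d_{T_j}(x_j,kx_j),\quad\text{for all }k\in K.\]
After subdividing the trees to remove inversions, the lemma follows.
\end{proof}

\begin{thm}\label{thm:cube}
Let $G$ be a finitely presented group with (LR). If $G$ acts on a CAT(0) cube complex $X$ with locally virtually special vertex stabilizers, then $G$ is virtually special.
\end{thm}

\begin{proof}
Let $K$ and $T_1,\dots,T_m$ be given by \Cref{lem:tracks}, and suppose that $H_0=K$ is not virtually special. By \Cref{prop:tree}, there is a finitely generated subgroup $H_1\leqslant H_0$ that fixes a vertex of $T_1$ and is not virtually special. The group $H_1$ is finitely presented and has (LR), so we can apply the same argument to its action on $T_2$, and so on. We arrive at a finitely generated subgroup $H_m$ that is not virtually special and has bounded orbits in $X$.

By a theorem of Gerasimov \cite{Gerasimov}, a group with bounded orbits in a CAT(0) cube complex, of finite or infinite dimension, has a finite orbit of vertices. So a finite index subgroup of $H_m$ fixes a vertex of $X$ and is therefore virtually special. This is a contradiction.
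\end{proof}

We can now prove the remaining statements from the Introduction.

\begin{proof}[Proof of \Cref{thm:main}]
The implications (ii)$\Rightarrow$(i) and (iv)$\Rightarrow$(i) follow from \Cref{thm:cube} and \Cref{thm:RFRS}, respectively.

For (iii)$\Rightarrow$(i), let $\mathcal C$ be the class of groups in which every finitely presented subgroup with (LR) is virtually special. Suppose that a finite index subgroup $A'$ of a group $A$ acts on a tree with vertex stabilizers in $\mathcal C$, and let $H\leqslant A$ be finitely presented with (LR). Every finitely generated subgroup of $H$ is finitely presented with (LR), so the vertex stabilizers in $H\cap A'$ are locally virtually special. By \Cref{prop:tree}, $H$ is virtually special. Thus $A\in\mathcal C$, and it follows that $\cH\subseteq\mathcal C$.

Conversely, suppose that a subgroup of index $n$ in $G$ embeds in a right-angled Artin group $R$. This subgroup acts freely on the universal cover $X$ of the Salvetti complex of $R$, and the induced action of $G$ on the CAT(0) cube complex $X^n$ has finite stabilizers. This gives (ii). If $R\neq\{1\}$ then $R$ is an HNN-extension of a right-angled Artin group with fewer generators, so by induction all subgroups of $R$ belong to $\cH$. This gives (iii). Finally, $R$ is virtually RFRS and has finite cohomological dimension, which gives (iv).
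\end{proof}

\begin{proof}[Proof of \Cref{cor:hyp}]
By \Cref{thm:main}, $G$ is finitely generated and virtually RFRS in both cases. We may assume that it is infinite. Apply \Cref{thm:split-full} to a RFRS subgroup of finite index, obtaining $K$, $\varphi$ and $T$. As $G$ does not contain $\Z^2$, \Cref{lem:product} shows that the vertex stabilizers have no essential factors. So all vertex and edge stabilizers are free of finite rank, and $\ker\varphi$ is free by \Cref{thm:split-full}.(iv). Hence $K$ is free-by-cyclic.

Next we use the standard observation that retracts are malnormal in torsion-free groups without $\Z^2$ (cf.\ \cite[Lemma~4.4]{Linton}). Let $e$ be an edge of $T$, and let $\rho:K_1\to K_e$ be a retraction from a finite index subgroup $K_1\leqslant K$. Suppose that $k\in K_1$ and $1\ne c\in K_e\cap K_{ke}$. Put $u=k\rho(k)^{-1}\in\ker\rho$, so that $ue=ke$. Then $u^{-1}cu\in K_e$, and applying $\rho$ gives $u^{-1}cu=c$. If $u\neq1$ then $\langle u,c\rangle\cong\Z^2$, because $K$ is torsion-free, $\rho(u)=1$ and $\rho(c)=c$. Hence $u=1$ and $ke=e$.

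Choose a finite index subgroup $K'\lhd K$ contained in such a group $K_1$ for one edge in each $K$-orbit. Then the stabilizers of distinct edges in the same $K'$-orbit intersect trivially. So any geodesic in $T$ with more edges than $K'\backslash T$ has trivial pointwise stabilizer; that is, the action is acylindrical.

The fundamental group of a finite acylindrical graph of hyperbolic groups with quasiconvex edge groups is hyperbolic \cite{BF,Kapovich}. Therefore $K$ and $G$ are hyperbolic. Virtual retracts are undistorted, so every finitely generated subgroup of $G$ is quasiconvex. In particular, the splitting of $K$ extends to a quasiconvex hierarchy, and a hyperbolic group with such a hierarchy is virtually compact special by \cite[Theorem~13.3]{Wise}.
\end{proof}

We finish with the partial answer to \Cref{q:all} mentioned in the Introduction.

\begin{cor}\label{cor:minimal}
Let $G$ be a finitely presented group with (LR) that has an element of infinite order. If every finitely generated subgroup of infinite index in $G$ is virtually special, then so is $G$.
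\end{cor}

\begin{proof}
A finite index subgroup of $G$ retracts onto an infinite cyclic group, and hence acts on a line with vertex stabilizers of infinite index. Now apply \Cref{prop:tree}.
\end{proof}

\end{document}
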